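# Algebraic representatives need not exist in codimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Picard and Albanese varieties are the universal abelian varieties receiving algebraically trivial divisors and zero-cycles. Murre constructed such a universal abelian variety in codimension two. We show that in every other positive codimension it can fail to exist, which answers a question going back to Samuel. More precisely, we give smooth complex projective fourfolds whose algebraically trivial one-cycles map regularly onto abelian varieties of arbitrarily large dimension. One of these fourfolds has no odd rational cohomology. Along the way we prove that the Abel–Jacobi image of a very general quintic threefold is free abelian up to a finite group.

## 1. Introduction

Let $X$ be a smooth projective variety over an algebraically closed field. Let $A^p(X)\subset CH^p(X)$ be the group of algebraically trivial cycle classes; it is divisible.

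Following Samuel [Sam], a homomorphism $\varphi$ from $A^p(X)$ to the points of an abelian variety is *regular* if, for every pointed smooth connected projective variety $(B,b_0)$ and every $e\in CH^p(X\times B)$, the map $b\mapsto\varphi(e_b-e_{b_0})$ is a morphism. In characteristic zero, allowing non-projective $B$ gives the same notion. An *algebraic representative* of $A^p(X)$ is an initial regular homomorphism. It is the purely algebraic candidate for an intermediate Jacobian.

### 1.1. Previous results

Algebraic representatives exist for $p=1$ and $p=\dim X$: they are the Picard and Albanese varieties. Barbieri-Viale and Kahn [BK] extended these two constructions to functors $\mathrm{RPic}$ and $\mathrm{LAlb}$ from Voevodsky's motives to complexes of 1-motives. For intermediate codimension there are constructions of Ayoub and Barbieri-Viale [AB] and of Walker [Wa], but their targets are not required to be of finite type.

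The best previous results on the existence problem are the following.

* An algebraic representative exists if and only if the targets of the surjective regular homomorphisms have bounded dimension (H. Saito [Sai]; see [Mu, Prop. 2.1]).
* It exists for $p=2$ (Murre [Mu], with a gap filled by Kahn [Ka]). Achter, Casalaina-Martin and Vial [ACV1] extended this to arbitrary base fields and record the general case as open.
* Over $\mathbb C$, the Abel–Jacobi map on $A^3(X)$ need not be universal (Ottem and Suzuki [OS]). In their example it lifts along a finite isogeny; see also [Wa, ACV2].

There were two opposing expectations. A conjecture recorded by Kleiman [Kl, p. 447], and restated in [HP, §1], says that the Abel–Jacobi map is universal up to isogeny. Kahn [Ka, Conj. 1] conjectured instead that $A^3$ has no algebraic representative for the product of a generic abelian threefold and a generic elliptic curve.

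### 1.2. New results

**Theorem A.** *Let $W$ be a complex quintic threefold or a principally polarized abelian threefold, and let $C$ be a smooth projective curve of genus $g\ge2$. Assume that the moduli point of the pair $(W,C)$ is generic over $\overline{\mathbb Q}$. Then for every $r$ there is a surjective regular homomorphism*
$$A^3(W\times C)\longrightarrow J(C)^r.$$
*In particular, $A^3(W\times C)$ has no algebraic representative.*

**Corollary B.** *Let $1\le p\le n$, and consider smooth complex projective varieties.*

1. *$A^p(X)$ has an algebraic representative for every $n$-fold $X$ if and only if $p\in\{1,2,n\}$.*
2. *It has one for every rational $n$-fold $X$ if and only if $p\le3$ or $p\ge n-1$.*
3. *There is a fourfold $X$ with $H^{\mathrm{odd}}(X,\mathbb Q)=0$ such that $A^3(X)$ maps regularly onto abelian varieties of arbitrarily large dimension.*

In (3) all intermediate Jacobians vanish. So the Abel–Jacobi map is not universal up to isogeny.

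Theorem A follows from two independent results. For a smooth complex projective variety $W$, let $J_h^p(W)$ be the subtorus of the intermediate Jacobian attached to the largest rational sub-Hodge structure of $H^{2p-1}(W)$ of type $\{(p,p-1),(p-1,p)\}$. Call a homomorphism $\mu:CH^p(W)\to\mathbb Z$ **admissible** if
$$\mu(y)=0\quad\text{for all }y\in CH^p(W)_{\rm hom}\text{ with }AJ(y)\in J^p_h(W).$$
An admissible homomorphism vanishes on $A^p(W)$.

**Theorem C.** *Let $W$ be a smooth connected complex projective variety, defined over a countable algebraically closed field $k_1\subset\mathbb C$. Let $C$ be a curve of genus $g\geq 2$ whose moduli point is generic over $k_1$. For every admissible $\mu:CH^p(W)\to\mathbb Z$ there is a regular homomorphism $\varphi_\mu:A^{p+1}(W\times C)\to J(C)$ with*
$$\varphi_\mu(y\times D)=\mu(y)\,D\qquad\text{for all }y\in CH^p(W),\ D\in \mathrm{Pic}^0(C).$$

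**Theorem D.** *Let $W$ be a very general quintic threefold or principally polarized abelian threefold. There is a homomorphism $CH^2(W)\to\bigoplus_{\mathbb N}\mathbb Z$ which is surjective on $CH^2(W)_{\rm hom}$ and whose coordinates are admissible. For the quintic, the image of the Abel–Jacobi map is the direct sum of a finite group and a free abelian group of countably infinite rank.*

Here "very general" means outside a countable union of locally closed analytic subsets of positive codimension.

The infinite rank in Theorem D is due to Clemens [Cl] and Nori [N1]. Totaro [To], building on Bloch and Esnault [BE], proved that $CH^2(W)/\ell$ is infinite for every prime $\ell$ in the abelian case. Neither statement produces homomorphisms to $\mathbb Z$. We need these, because a regular homomorphism must be defined without denominators.

### 1.3. Method and scope

Spread $C$ out over a cover of its moduli space, with total space $Y$. A cycle $z$ on $W\times Y$ gives a linear form $\gamma\mapsto\mu(z_*\gamma)$ on one-cycles of $Y$. A vanishing theorem for holomorphic 3-forms shows that, after normalizing $z$, this form is intersection with a divisor. The restriction of that divisor to $C$ is the required point of $J(C)$. In this way discrete invariants of the Griffiths group of $W$ become continuous invariants on $W\times C$.

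The use of products with a generic curve, and of its degenerations to control torsion, goes back to Schoen [Sc]. The vanishing theorem is in the spirit of Nori's connectivity theorem [N2]. The proof of Theorem D follows the idea of [BE] that bounded torsion forces non-divisibility. We replace their $p$-adic input by a vanishing torus, which treats all primes at once and applies to the Abel–Jacobi image itself.

Theorem A proves the analogue of Kahn's conjecture in every genus $g\ge2$. His genus-one example is not covered, because Lemma 2.3 fails in genus one. We prove nothing over $\overline{\mathbb Q}$ or in positive characteristic.

## 2. Construction of regular homomorphisms

Fix $W$, $p$ and $\mu$ as in Theorem C.

### 2.1. Models and matched pairs

Let $M$ be the smooth irreducible complex variety parametrizing tricanonically embedded smooth curves of genus $g$, with universal curve $\mathcal C\to M$. Put $K=\mathbb C(M)$ and let $k$ be an algebraic closure of $K$. Until the last step of §2.4, $C$ denotes the geometric generic curve over $k$, and $J$ its Jacobian.

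The Kodaira–Spencer map of $\mathcal C$ is everywhere surjective. For every prime $\ell$, the group $\mathrm{Gal}(k/K)$ acts on $J[\ell]$ through all of $\mathrm{Sp}_{2g}(\mathbb F_\ell)$, hence irreducibly [DM].

Let $V$ be a smooth connected projective $k$-variety, and write $W\times V$ for $W_k\times_kV$. A *model* of $V$ is a morphism $Y\to T$ of smooth connected projective complex varieties, where $\mathbb C(T)$ is a finite extension of $K$ in $k$, together with an isomorphism $V\simeq Y\times_T\operatorname{Spec}k$. Spreading out and resolution of singularities give the following facts.

* Finitely many cycles on $W\times V$ and line bundles on $V$ extend to some model.
* Any two models are dominated by a third.
* Given a model $Y$ of $V$, finitely many $k$-morphisms $V'\to V$ extend to morphisms $Y'\to Y$ for some model $Y'$ of $V'$.

A class $\tilde z\in CH^{p+1}(W\times Y)$ acts as a correspondence $\tilde z_*:CH_1(Y)\to CH^p(W)$.

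**Definition.** A pair $(z,L)\in CH^{p+1}(W\times V)\times\mathrm{Pic}(V)$ is *matched* if it extends to a pair $(\tilde z,\mathcal L)$ on some model $Y$ such that
$$\mu(\tilde z_*\gamma)=\deg(\mathcal L\cdot\gamma)\qquad\text{for all }\gamma\in CH_1(Y).\tag{1}$$

By the projection formula, (1) is preserved under pullback along any morphism $Y'\to Y$. Hence **matched pairs form a group, and they are stable under pullback along $k$-morphisms $V'\to V$.**

### 2.2. Uniqueness

**Lemma 2.1.** *A numerically trivial line bundle on a model of $C$ is trivial on $C$.*

*Proof.* The restrictions of such bundles, over all models, form a Galois-stable subgroup $\Theta\subset J(k)$. Suppose that a numerically trivial bundle $\mathcal L$ on $Y$ restricts to $L\neq0$.

We first show that $\Theta$ has nonzero torsion. If the restriction homomorphism $\mathrm{Pic}^0(Y)_k\to J$ is nonzero, it is nonzero on some torsion point, and torsion points are defined over $\mathbb C$. If it is zero, then $L$ is torsion, because a power of $\mathcal L$ lies in $\mathrm{Pic}^0(Y)$. By irreducibility, $J[\ell]\subset\Theta$ for some prime $\ell$.

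Choose a model $Y\to T$ on which all points of $J[\ell]$ extend to numerically trivial bundles. Over a dense open subset $T^\circ$, the family is pulled back from $\mathcal C$, and these bundles give the $\ell^{2g}$ distinct $\ell$-torsion points on every fibre.

Since $T^\circ$ dominates $\overline M_g$, there are a smooth projective curve $R$, a map $R\to T$ meeting $T^\circ$, and a point $v\in R$ whose image in $\overline M_g$ is an irreducible nodal curve. After a finite cover of $R$, we may assume that the generic curve over $R$ has a rational point. Let $Y_R$ be a resolution of the main component of $Y\times_TR$.

Our bundles pull back to bundles of degree zero on every component of the fibre of $Y_R$ over $v$. By Raynaud's theorem [BLR, 9.5/4], they are sections of the identity component of the Néron model of the Jacobian at $v$. In characteristic zero, distinct torsion sections have distinct reductions. So the special fibre of this identity component is a connected commutative group of dimension $g$ with $\ell^{2g}$ points killed by $\ell$. It must be an abelian variety. Thus the Jacobian has good reduction at $v$, which contradicts the choice of $v$. ∎

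**Lemma 2.2.** *If $(0,L)$ is matched on $C$, then $L$ is trivial.*

*Proof.* Let $(\tilde z,\mathcal L)$ satisfy (1) on $Y\to T$. After enlarging the model, $\tilde z$ vanishes over the generic point of $T$. By the localization sequence, $\tilde z=\sum n_i[Z_i]$, where the image $V_i\subset Y$ of each subvariety $Z_i$ does not dominate $T$.

Let $j_i:\tilde V_i\to Y$ be a resolution of $V_i$, and let $Z_i'\subset W\times\tilde V_i$ be the strict transform of $Z_i$. Then
$$[Z_i]_*\gamma=[Z_i']_*(j_i^*\gamma).$$
If $\operatorname{codim}V_i\ge2$, then $j_i^*\gamma=0$. If $V_i$ is a divisor, then $j_i^*\gamma$ is a zero-cycle of degree $V_i\cdot\gamma$. Since $\mu$ kills algebraically trivial cycles, in this case
$$\mu([Z_i]_*\gamma)=m_i\,(V_i\cdot\gamma),\qquad m_i=\mu([Z_i']_*(\text{point}))\in\mathbb Z.$$
Hence $\mathcal L(-\sum n_im_iV_i)$ is numerically trivial, where the sum runs over the divisors among the $V_i$. Its restriction to $C$ is $L$, so Lemma 2.1 applies. ∎

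### 2.3. Existence

**Lemma 2.3.** *Let $T\to M$ be étale, and let $\mathcal B\to T$ be smooth and projective with connected fibres. Let $c_0$ and $b_0$ be sections of $\mathcal C_T$ and $\mathcal B$. Let $\alpha$ be a closed holomorphic 3-form on $\mathcal C_T\times_T\mathcal B$ whose pullbacks to $c_0\times_T\mathcal B$ and $\mathcal C_T\times_Tb_0$ vanish. Then $\alpha=0$.*

*Proof.* Regard $\pi:\mathcal C_T\times_T\mathcal B\to\mathcal B$ as a family of curves. Let $b\in\mathcal B$ lie over $t$, and let $\kappa:T_b\mathcal B\to H^1(C_t,T_{C_t})$ be the Kodaira–Spencer map. It is surjective, and it kills vectors tangent to $B_t$.

For $v,w\in T_b\mathcal B$, contracting $\alpha$ with local lifts of $v$ and $w$ gives a form $a(v,w)\in H^0(C_t,\Omega^1)$ that is independent of the lifts. Thus $a$ is a 2-form on $\mathcal B$ with values in the Hodge bundle. Since $d\alpha=0$, the Katz–Oda description of the Gauss–Manin connection [KO] gives $\nabla a=0$. Modulo $F^1$ this reads
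$$\kappa(u)\,a(v,w)+\kappa(v)\,a(w,u)+\kappa(w)\,a(u,v)=0\quad\text{in }H^1(C_t,\mathcal O).$$
Take $w$ tangent to $B_t$ and put $\beta(v)=a(v,w)$. Then
$$\kappa(u)\,\beta(v)=\kappa(v)\,\beta(u).\tag{2}$$

For $x\in C_t$, choose $u_x$ such that $\kappa(u_x)\in H^0(C_t,(\Omega^1)^{\otimes2})^\vee$ is evaluation at $x$ in a local coordinate. These are the Schiffer variations. They span $H^1(C_t,T_{C_t})$, and
$$\kappa(u_x)\,\omega=\omega(x)\,\mathrm{ev}_x\quad\text{in }H^1(C_t,\mathcal O)=H^0(C_t,\Omega^1)^\vee .$$
If $\kappa(v)=0$, then (2) gives $\beta(v)(x)=0$ for all $x$, so $\beta(v)=0$. Equation (2) also gives
$$\beta(u_y)(x)\,\mathrm{ev}_x=\beta(u_x)(y)\,\mathrm{ev}_y.$$
Since $g\ge2$, the canonical map is finite. So for fixed $y$, the forms $\mathrm{ev}_x$ and $\mathrm{ev}_y$ are linearly independent for almost all $x$. Hence $\beta(u_y)=0$ for all $y$, and $\beta=0$.

It follows that $a$ is a section of the pullback to $\mathcal B$ of a vector bundle on $T$, namely $\Omega_T^2$ tensored with the Hodge bundle. The fibres $B_t$ are projective and connected, so $a$ comes from $T$. It vanishes along $b_0$, so $a=0$.

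Therefore $\alpha$ is a section of $\pi^*\Omega^3_{\mathcal B}$, and so it comes from $\mathcal B$. It vanishes along $c_0$, so $\alpha=0$. ∎

Fix a point $c_0\in C(k)$.

**Lemma 2.4.** *Let $(B,b_0)$ be a pointed smooth connected projective $k$-variety, and let $e\in CH^{p+1}(W\times C\times B)$. Define endomorphisms of $C\times B$ by $\rho_1(c,b)=(c_0,b)$ and $\rho_2(c,b)=(c,b_0)$. There are an integer $m\ge1$ and $L\in\mathrm{Pic}(C\times B)$ such that*
$$\big(m(1-\rho_1^*)(1-\rho_2^*)e,\ L\big)$$
*is matched.*

*Proof.* Extend $e$ to a class $z_0$ on $W\times Y_0$, for some model $Y_0$. Choose a model $Y$ on which $\mathrm{id},\rho_1,\rho_2,\rho_1\rho_2$ extend to morphisms $h_0,h_1,h_2,h_3:Y\to Y_0$. Put
$$z=(h_0^*-h_1^*-h_2^*+h_3^*)z_0,\qquad n=\dim W,\qquad d=\dim Y.$$

Let $\eta\in H^{n-p+2,\,n-p-1}(W)$. Then $z^*\eta\in H^{3,0}(Y)$ is a closed holomorphic 3-form. Over a dense open subset of its base, $Y$ is a fibre product as in Lemma 2.3, and there
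$$z^*\eta=(1-\rho_1^*)(1-\rho_2^*)\,h_0^*(z_0^*\eta).$$
Lemma 2.3 gives $z^*\eta=0$.

By duality and complex conjugation, $z_*:H^{2d-3}(Y)\to H^{2p-1}(W)$ kills $H^{d-3,d}(Y)$ and $H^{d,d-3}(Y)$. Its image is therefore a rational sub-Hodge structure of type $\{(p,p-1),(p-1,p)\}$.

For $\gamma\in CH_1(Y)_{\rm hom}$ we get $AJ(z_*\gamma)=z_*AJ(\gamma)\in J_h^p(W)$, and so $\mu(z_*\gamma)=0$. Homological and numerical equivalence agree on one-cycles with rational coefficients [Li]. Hence $\gamma\mapsto\mu(z_*\gamma)$ is intersection with a $\mathbb Q$-divisor on $Y$. Clearing denominators proves the lemma. ∎

### 2.4. Proof of Theorem C

For $z\in CH^{p+1}(W\times C)$ put $z^\natural=z-(z|_{W\times c_0})\times C$.

Let $B,e,m,L$ be as in Lemma 2.4. The bundle $L$ induces a homomorphism $f:\mathrm{Alb}(B)\to J$. Pull the matched pair back along the maps $c\mapsto(c,b)$ and add the results. For every zero-cycle $\beta$ of degree zero on $B$, we find that
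$$\big(e(m\beta)^\natural,\ f(\operatorname{alb}\beta)\big)\quad\text{is matched on }C.\tag{3}$$

*Definition of $\varphi_\mu$.* Every $z\in A^{p+1}(W\times C)$ has the form $e(\beta')$ for some $B$, some $e$ and some zero-cycle $\beta'$ of degree zero. The group of such zero-cycle classes is divisible, so $\beta'=m\beta$ for some $\beta$. By (3), $z^\natural$ is matched with a point of $J(k)$. By Lemma 2.2 this point is unique; call it $\varphi_\mu(z)$. Since matched pairs form a group, $\varphi_\mu$ is a homomorphism.

*Regularity.* For arbitrary $B$ and $e$, (3) says that
$$m\,\varphi_\mu(e(\beta))=f(\operatorname{alb}\beta).$$
By Roitman's theorem [Ro], the Albanese map is an isomorphism on torsion. So every point of $\mathrm{Alb}(B)[m]$ is $\operatorname{alb}\beta$ for some $\beta$ with $m\beta=0$, and $f$ kills $\mathrm{Alb}(B)[m]$. Hence $f=mf'$ for a homomorphism of abelian varieties $f'$.

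The homomorphism $\beta\mapsto\varphi_\mu(e(\beta))-f'(\operatorname{alb}\beta)$ has divisible source and is killed by $m$, so it is zero. Therefore
$$\varphi_\mu(e_b-e_{b_0})=f'(\operatorname{alb}(b-b_0)),$$
which is a morphism in $b$.

*Values on products.* Let $y$ be a class in $CH^p(W)$, defined over $\mathbb C$, and let $D\in J(k)$. Extend $D$ to a line bundle $\mathcal L$ on a model. The pair $(y\times c_1(\mathcal L),\ \mathcal L^{\otimes\mu(y)})$ satisfies (1), and $(y\times D)^\natural=y\times D$. So $\varphi_\mu(y\times D)=\mu(y)D$.

*Return to $\mathbb C$.* The generic curve over $k$ and the complex curve of Theorem C are both base changes of one curve over $k_2=\overline{k_1(M_g)}$. The fields $k$ and $\mathbb C$ are algebraically closed and have the same transcendence degree over $k_2$. A $k_2$-isomorphism $k\simeq\mathbb C$ transports $\varphi_\mu$ to a regular homomorphism on the complex variety $W\times C$. The product formula then holds for every $y$ defined over $k_1$.

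Every class on $W$ is algebraically equivalent to one defined over $k_1$. It remains to treat $y=y_b-y_{b_0}$, where $y_b$ is a family over a smooth projective curve $B$. By regularity, applied with the Poincaré bundle, the map
$$(b,D)\longmapsto\varphi_\mu\big((y_b-y_{b_0})\times D\big)$$
is a morphism $B\times J(C)\to J(C)$. It vanishes on $b_0\times J(C)$ and on $B\times0$, so it is zero by the rigidity lemma. Since $\mu(y)=0$, the formula holds in this case too. ∎

## 3. Freeness of the Abel–Jacobi image

Let $\mathcal W\to S$ be the universal smooth quintic threefold, or the universal principally polarized abelian threefold with symplectic level-3 structure. Both families are defined over $\overline{\mathbb Q}$.

Let $H$ be the local system with fibres $H^3(W_s,\mathbb Z)$, and let $P\subset H$ be its primitive part. For quintics $P=H$. Write $J(P)\subset J(H)$ for the corresponding families of complex tori.

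### 3.1. Three properties of these families

**(P1)** *Every finite-index subgroup of $\pi_1(S)$ acts irreducibly on $P_{\mathbb Q}$. For very general $s$, the Hodge structure $P_{s,\mathbb Q}$ is simple and has a nonzero $(3,0)$ part.*

For quintics the monodromy is Zariski dense in the symplectic group [D3, 4.4.1]. For abelian threefolds it is a congruence subgroup of $\mathrm{Sp}_6(\mathbb Z)$, acting on the primitive part of $\Lambda^3\mathbb Q^6$. Simplicity follows because the very general Mumford–Tate group contains a finite-index subgroup of the monodromy group [D2, 7.5].

**(P2)** *For very general $s$, the group $AJ(CH^2(W_s)_{\rm hom})\cap J(P_s)$ has infinite rank.*

For quintics this is Clemens's theorem [Cl]; see also [Vo]. For abelian threefolds we recall Nori's argument [N1], since we need its Abel–Jacobi form.

Outside the codimension-two locus of products, Torelli space is a double cover of Siegel space, branched along the hyperelliptic divisor $\mathfrak D$. The primitive part of the Abel–Jacobi invariant of a fixed multiple of the Ceresa cycle is a non-torsion section $\nu$ of $J(P)$ on this cover. The covering involution changes its sign [Ce, Ha].

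For $\gamma\in\mathrm{Sp}_6(\mathbb Q)$, isogenies $W_{\gamma\tau}\to W_\tau$ carry $\nu$ to a two-valued non-torsion section $\pm\nu_\gamma$ of $J(P)$. Its values are Abel–Jacobi invariants of cycles. It changes sign exactly around $\gamma^{-1}\mathfrak D$.

There are infinitely many distinct divisors $\gamma^{-1}\mathfrak D$. Otherwise, by density of $\mathrm{Sp}_6(\mathbb Q)$, the stabilizer of $\mathfrak D$ would be a closed subgroup of finite index in the connected group $\mathrm{Sp}_6(\mathbb R)$. It would then be the whole group, which acts transitively.

Any finite set of germs $\nu_\gamma$ with distinct branch divisors consists of monodromy eigenvectors with distinct characters. So these germs are linearly independent over $\mathbb Q$, and so are their values at a very general point.

**(P3)** *There exist*

* *a smooth curve $R_0\to S$, with a puncture that has local coordinate $q$;*
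* *a projective compactification $\overline{\mathcal W}_0$ of $\mathcal W_{R_0}$;*
* *a holomorphic map $h:\Delta^4\to\overline{\mathcal W}_0$ from a polydisc, which embeds $(\Delta^*)^4$ in $\mathcal W_{R_0}$ and satisfies $q\circ h=x_0x_1x_2x_3$.*

*Moreover, the class $\delta\in H_3(W_q,\mathbb Z)$ of the torus $\{|x_i|=r_i,\ x_0x_1x_2x_3=q\}$ pairs nontrivially with $P$.*

For quintics take the pencil $X_0X_1X_2X_3X_4=q\sum X_i^5$. In the chart $X_4=1$, near the origin, put $x_0=X_0/\sum X_i^5$ and $x_i=X_i$ for $i=1,2,3$. The holomorphic 3-form is a unit times $d\log x_1\wedge d\log x_2\wedge d\log x_3$. So its period on $\delta$ is nonzero for small $q$.

For abelian threefolds take the fibre cube of the universal elliptic curve near a cusp. At a triple of nodes it has equations $u_iv_i=q$ for $i=1,2,3$. Put $u_1=x_1$, $u_2=x_1x_2$, $u_3=x_1x_2x_3$ and $q=x_0x_1x_2x_3$. Then $\delta$ is the product of the three vanishing circles, and the holomorphic 3-form again has nonzero period on it.

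### 3.2. Two lemmas on normal functions

Let $T$ be a smooth connected quasi-projective variety over $S$. A fibrewise homologically trivial class $Z\in CH^2(\mathcal W_T)$ has a holomorphic normal function $\nu_Z:T\to J(H)$. Every holomorphic section $\nu$ of $J(H)$ has a class $[\nu]\in H^1(T,H)$, namely the class of the torsor of its local lifts to $(H\otimes\mathcal O)/F^2$.

We use the following standard description when the base is a curve $R$; compare [Ca]. Choose a cycle representing $Z$, with support $\Sigma$. Shrink $R$ so that it is affine, $\Sigma$ has relative dimension one, and the pair $(\mathcal W_R,\Sigma)$ is topologically locally trivial over $R$. Put $\mathcal U=\mathcal W_R\setminus\Sigma$. There is an exact sequence of mixed Hodge structures
$$0\to H^3(W_t)\to H^3(U_t)\to H^4_{\Sigma_t}(W_t),$$
whose last term has type $(2,2)$. In particular $H^3(U_t)$ has weights at most $4$.

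The class of $Z_t$ lifts to some $e_t\in H^3(U_t,\mathbb Z)$, which can be chosen locally flat in $t$. Up to a sign convention, $\nu_Z(t)$ is represented by $e_t$ in
$$H^3(U_t,\mathbb C)/F^2=H^3(W_t,\mathbb C)/F^2 .$$
Thus $[\nu_Z]$ is the class of the torsor of integral lifts of $Z_t$. Since $R$ is an affine curve, the Leray spectral sequence shows that
$$H^3(\mathcal U,\mathbb Q)\longrightarrow H^3(U_t,\mathbb Q)^{\pi_1(R)}\quad\text{is surjective.}\tag{4}$$

The first lemma is the usual rigidity of normal functions.

**Lemma 3.1.** *If $n[\nu_Z]=0$, then $n\nu_Z$ takes values in the subtorus attached to $H^{\pi_1(T)}$.*

*Proof.* By restriction to general curve sections and continuity, we may assume that $T=R$ is a curve as above. Then $nZ_t$ has an invariant integral lift. By (4), the invariants form a mixed sub-Hodge structure. By strictness, $nZ_t$ also has an invariant lift in $F^2$. The difference of the two lifts is an invariant class in $H^3(W_t,\mathbb C)$ that represents $n\nu_Z(t)$. ∎

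A torsion normal function is a flat section of $H\otimes\mathbb Q/\mathbb Z$. So it can be paired with integral homology classes.

**Lemma 3.2.** *Let $R\to R_0$ be a nonconstant map of smooth connected curves. There are a point $t\in R$ and a parallel transport $\delta_t\in H_3(W_t,\mathbb Z)$ of $\delta$ such that*
$$\langle\nu_Z(t),\delta_t\rangle=0\quad\text{in }\mathbb Q/\mathbb Z$$
*for every fibrewise homologically trivial $Z\in CH^2(\mathcal W_R)$ with $\nu_Z$ torsion.*

*Proof.* Choose a puncture of $R$ over that of $R_0$, with a local coordinate $\tau$ such that $q=\tau^m$. Choose positive real numbers $a_0,\dots,a_3$ with sum $1$ that are linearly independent over $\mathbb Q$. For small real $\tau>0$ consider the torus
$$\delta_\tau=\{|x_i|=q^{a_i},\ x_0x_1x_2x_3=q\}\subset W_\tau .$$
The pairing $\langle\nu_Z(\tau),\delta_\tau\rangle$ is constant in $\tau$. So it suffices to fix $Z$ and prove that the pairing vanishes for $\tau$ sufficiently small. Shrink $R$ and define $\mathcal U$ as above. Let $j:\mathcal U\hookrightarrow\overline{\mathcal U}$ be a smooth projective compactification with normal crossing boundary.

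*Step 1. For small $\tau$ the torus $\delta_\tau$ lies in $\mathcal U$, and it converges uniformly to a point $\xi\in\overline{\mathcal U}$ as $\tau\to0$.*

The substitution $x_i=y_i^m$, $\tau=y_0y_1y_2y_3$ defines a holomorphic map from a polydisc to the closure of $\mathcal W_R$ in $\overline{\mathcal W}_0\times\overline R$. Its image has nonempty interior. The torus $\delta_\tau$ is the image of the set
$$\{|y_i|=\tau^{a_i},\ y_0y_1y_2y_3=\tau\}.$$
On this set, any nonzero convergent power series equals $c\,y^I(1+o(1))$ uniformly, with $c\ne0$. Here $I$ is the unique exponent in its support that minimizes $\sum a_iI_i$.

The preimage of the complement of $\mathcal U$ is contained in the zero set of such a series. So $\delta_\tau\subset\mathcal U$ for small $\tau$.

A nonzero rational function on $\mathcal U$ pulls back to a quotient of two such series. It is therefore $c\,y^I(1+o(1))$ with $I\in\mathbb Z^4$. We have $|y^I|=\tau^{\sum a_iI_i}$, and this exponent is nonzero unless $I=0$. So the function tends uniformly on $\delta_\tau$ to $0$, to $\infty$, or to $c$. Applying this to the ratios of the projective coordinates of $\overline{\mathcal U}$ proves the claim.

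*Step 2. The weight argument.*

Since $\nu_Z$ is torsion, locally there is a flat section $\tilde\nu$ of $H_{\mathbb Q}$ lifting $\nu_Z$ such that $e'_t=e_t-\tilde\nu_t$ lies in $F^2$. The space $F^2H^3(W_t)$ contains no nonzero rational class, so $e'_t$ is the unique rational lift of $Z_t$ in $F^2$. It is flat and unique, hence invariant under monodromy.

By (4) and strictness for the weight filtration, $e'_t$ is the restriction of a class $e'\in H^3(\mathcal U,\mathbb Q)$ of weight at most $4$. By Deligne's construction of the weight filtration [D1, §3.2], every class of weight at most $5$ maps to zero in $H^0(\overline{\mathcal U},R^3j_*\mathbb Q)$. So $e'$ vanishes on $O\cap\mathcal U$ for some neighbourhood $O$ of $\xi$.

By Step 1, $\delta_\tau\subset O\cap\mathcal U$ for small $\tau$. Hence $\langle e'_\tau,\delta_\tau\rangle=0$, and
$$\langle\tilde\nu_\tau,\delta_\tau\rangle=\langle e_\tau,\delta_\tau\rangle\in\mathbb Z.\qquad∎$$

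### 3.3. Proof of Theorem D

Consider pairs $(T,Z)$ defined over $\overline{\mathbb Q}$ such that:

* $T$ is smooth and connected;
* $T\to S$ is projective, surjective and generically finite;
* $Z\in CH^2(\mathcal W_T)$ is fibrewise homologically trivial.

There are countably many such pairs. So a very general point $s\in S(\mathbb C)$ is generic over $\overline{\mathbb Q}$, satisfies (P1) and (P2), and has the following property.

**(G)** *For each pair $(T,Z)$, if $\nu_Z$ vanishes at one point over $s$, then it vanishes identically. If it lies in $J(P)$ at one point over $s$, then it does so everywhere.*

Put $W=W_s$, and let $F\subset\mathbb C$ be the algebraic closure of $\overline{\mathbb Q}(s)$. The homologically trivial classes on $W$ defined over $F$ are exactly the classes $Z_t$, for pairs $(T,Z)$ and points $t$ over $s$. Consider the countable group
$$\Lambda=AJ\big(CH^2(W_F)_{\rm hom}\big)\cap J(P_s).$$

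*Step 1. The torsion subgroup of $\Lambda$ is finite.*

Let $x=\nu_Z(t)\in\Lambda$ be torsion. By (G), $\nu_Z$ is torsion. We may take $T\to S$ generically Galois. The Galois conjugates of $Z$ extend to $\mathcal W_T$ and have torsion normal functions. Their values at $t$ make up the $\pi_1(S,s)$-orbit of $x$.

Since $T\to S$ is surjective, there is a smooth curve $R\to T\times_SR_0$ dominating $R_0$. Apply Lemma 3.2 to the pullbacks of all the conjugates of $Z$. Then transport the resulting homology class along a path in $T$ to $t$. We obtain one parallel transport of $\delta$ that annihilates the whole orbit of $x$. Equivalently, every parallel transport of $\delta$ to $s$ annihilates $x$.

These transports generate a subgroup of $\mathrm{Hom}(P_s,\mathbb Z)$ that does not depend on $x$. It is nonzero by (P3) and stable under monodromy, so it has finite index by (P1). Its annihilator in $P_s\otimes\mathbb Q/\mathbb Z$ is therefore finite.

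Let $N\ge1$ be an integer killing the torsion of $\Lambda$.

*Step 2. Every finite-rank subgroup $\Lambda_0\subset\Lambda$ is finitely generated.*

Choose $\lambda_1,\dots,\lambda_r\in\Lambda_0$ forming a basis of $\Lambda_0\otimes\mathbb Q$. Write $\lambda_i=\nu_i(t)$, where the $\nu_i$ are normal functions of cycles over a common $T$.

The classes $[\nu_i]\in H^1(T,H_{\mathbb Q})$ are linearly independent. Indeed, suppose $\sum m_i[\nu_i]=0$ with $m_i\in\mathbb Z$. By Lemma 3.1, a multiple of $\sum m_i\lambda_i$ lies in the subtorus attached to $H^{\pi_1(T)}$. The image of $\pi_1(T)$ has finite index in $\pi_1(S)$, so by (P1) this subtorus meets $J(P_s)$ in a finite group. Hence all $m_i$ vanish.

So $\lambda_i\mapsto[\nu_i]$ defines an injective linear map
$$c:\Lambda_0\otimes\mathbb Q\longrightarrow H^1(T,H_{\mathbb Q}).$$
Since $H^1(T,H)$ is finitely generated, it suffices to show that $Nc(\lambda)$ is an integral class for every $\lambda\in\Lambda_0$.

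Write $m\lambda=\sum m_i\lambda_i$ with $m\ge1$, and put $\nu=\sum m_i\nu_i$. We have $\lambda=\nu_Z(t')$ for some pair $(T',Z)$ with a projective generically finite map $(T',t')\to(T,t)$. By (G), $m\nu_Z=\nu$ on $T'$.

The $m$-th roots of $\nu$ in $J(H)$ form a finite unramified covering of $T$. The section $\nu_Z$ maps $T'$ into one connected component $\tilde T$ of this covering. This map is proper and generically finite, so it is surjective.

The points of $\tilde T$ over $t$ are therefore values of $\nu_Z$ at points over $s$. By (G) they lie in $\Lambda$. They differ from each other by torsion, so they become equal after multiplication by $N$. Thus multiplication by $N$ maps $\tilde T$ onto a covering of $T$ of degree one. This covering is a holomorphic section $\nu'$ with $m\nu'=N\nu$. It follows that $Nc(\lambda)=[\nu']$ is integral.

*Step 3. Conclusion.*

Pontryagin's criterion [Fu, Thm. 19.1] says that a countable torsion-free abelian group is free if all its finite-rank subgroups are free. So $\Lambda/\text{torsion}$ is free.

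Choose a self-correspondence $\Pi$ of $W_F$ that acts on $H^3$ as a positive multiple of the Lefschetz projector onto $P_s$. For quintics take the identity; for abelian varieties see [Li]. By (P1), $\Pi_*$ kills $J^2_h(W)$. Every cycle on $W$ is algebraically equivalent to one defined over $F$. Hence
$$y\longmapsto AJ(\Pi_*y)$$
maps $CH^2(W)_{\rm hom}$ into $\Lambda$, and it kills every $y$ with $AJ(y)\in J_h^2(W)$.

The image of this map in $\Lambda/\text{torsion}$ is free, and it has infinite rank by (P2). Since $H^4(W,\mathbb Z)$ is finitely generated and free, $CH^2(W)_{\rm hom}$ is a direct summand of $CH^2(W)$. Composing with a projection onto it gives the required homomorphism to $\bigoplus_{\mathbb N}\mathbb Z$.

For the quintic, $\Lambda$ is the whole Abel–Jacobi image. This gives the last assertion. ∎

## 4. Proofs of Theorem A and Corollary B

**Proof of Theorem A.** Take $W$ as in §3.3 and $C$ generic over $F$. Let $\mu_1,\dots,\mu_r$ be the first $r$ coordinates in Theorem D. Choose $y_j\in CH^2(W)_{\rm hom}$ with $\mu_i(y_j)=1$ for $i=j$ and $0$ otherwise. By Theorem C,
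$$\Phi=(\varphi_{\mu_1},\dots,\varphi_{\mu_r}):A^3(W\times C)\longrightarrow J(C)^r$$
is regular. It sends $\sum y_j\times D_j$ to $(D_1,\dots,D_r)$, so it is surjective.

Any two pairs $(W,C)$ of the same type that are generic over $\overline{\mathbb Q}$ are conjugate under $\mathrm{Aut}(\mathbb C)$. The conclusion is invariant under conjugation, so it holds for all of them. Finally, an algebraic representative would surject onto $J(C)^r$ for every $r$, which is impossible. ∎

**Proof of Corollary B.** Call $A^p(X)$ *unbounded* if it maps regularly onto abelian varieties of arbitrarily large dimension. By Saito's criterion, this holds exactly when $A^p(X)$ has no algebraic representative. If a correspondence induces a surjection $A^{p'}(X')\to A^p(X)$ and $A^p(X)$ is unbounded, then so is $A^{p'}(X')$. Let $X_0=W\times C$ be as in the preceding proof.

(1) Existence for $p=1,2,n$ was recalled in §1.1. For $3\le p\le n-1$, the projective bundle formula gives a surjection $A^p(X_0\times\mathbb P^{n-4})\to A^3(X_0)$ induced by a correspondence.

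(2) A general projection maps $X_0$ finitely and birationally onto a subvariety of $\mathbb P^6$. Embedded resolution gives a rational sixfold $Q$ in which the strict transform $X_1$ is smooth. Since $X_0$ is the normalization of its image, there is a birational morphism $X_1\to X_0$. The blow-up formula and pushforward give surjections
$$A^4(\mathrm{Bl}_{X_1}Q)\to A^3(X_1)\to A^3(X_0).$$
Taking products with $\mathbb P^{n-6}$ gives rational counterexamples for all $4\le p\le n-2$.

Conversely, let $X$ be rational. By Bloch and Srinivas [BS], a multiple of the diagonal is the sum of a multiple of $X\times\{x\}$ and a cycle pushed forward from $\tilde D\times X$, where $\tilde D$ resolves a divisor in $X$. Apply this decomposition and its transpose, and use divisibility. We obtain surjections
$$A^{n-1}(\tilde D)\to A^{n-1}(X),\qquad A^2(\tilde D)\to A^3(X),$$
both induced by correspondences. Their sources have algebraic representatives, so their targets are not unbounded.

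(3) Let $W$ be an abelian threefold and let $C$ have genus two. Let $\iota$ act on $X_0$ by $-1$ on $W$ and by the hyperelliptic involution on $C$. Its fixed points are isolated. Blow them up and take the quotient by $\iota$; the result is a smooth projective fourfold $X$.

The involution acts by $(-1)^i$ on $H^i(X_0,\mathbb Q)$, and the blow-ups add only even cohomology. Hence $H^{\rm odd}(X,\mathbb Q)=0$.

Pulling back to the blow-up and pushing down gives a map $A^3(X)\to A^3(X_0)$ induced by a correspondence. Its image contains $z+\iota^*z$ for every $z\in A^3(X_0)$.

For $y\in CH^2(W)_{\rm hom}$ we have $AJ(y+(-1)^*y)=0$, so $\mu_i((-1)^*y)=-\mu_i(y)$. The hyperelliptic involution acts by $-1$ on $J(C)$. For $z=\sum y_j\times D_j$ we therefore get
$$\Phi(z+\iota^*z)=(2D_1,\dots,2D_r).$$
So the composite $A^3(X)\to J(C)^r$ is regular and surjective. ∎
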